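\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{defi}{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Rs}{\mathbb{R}^d\setminus\{0\}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title[Kraichnan's model without isotropy]
{Phases, regularisation and Yaglom's law for Kraichnan's model without isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a scalar transported in $\R^d$, $d\ge2$, by a Gaussian velocity field which is white in time and whose increments are non-degenerate and self-similar at small scales, with exponent $\xi/2\in(0,1)$. Neither isotropy nor incompressibility is assumed. We show that particles split, and energy is dissipated in the limit of zero diffusivity, if and only if a principal eigenvalue $\lambda$ on the sphere is positive. This always holds for $\xi\le1$, and it can fail in every dimension as soon as $\xi>1$. Square integrable data gain $1-\xi/2$ derivatives whatever the sign of $\lambda$, with an unavoidable logarithmic loss when $\lambda=0$. When $\lambda>0$ and the anisotropy is smooth, the second order structure function is asymptotic, in each direction, to the dissipated energy times a homogeneous function which does not depend on the data. This last result rests on a duality between the two-point motion and a self-similar jump process of wave vectors.
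\end{abstract}

\maketitle

\section{Introduction}

A scalar stirred by a rough velocity field may go on losing energy when its diffusivity $\nu$ tends to $0$. According to Obukhov, Corrsin and Yaglom, its mean square increments should then depend on the large scales only through the amount of energy which is lost. The usual test of these predictions is Kraichnan's model \cite{kr}. There the velocity is Gaussian and white in time, and its increment over a small vector $z$ has a covariance close to $2D(z)$, where $D$ is homogeneous of degree $\xi\in(0,2)$. The model is well understood when it is isotropic, in which case
\begin{equation}\label{iso}
D(z)=|z|^\xi\Big(b_\parallel\frac{zz^T}{|z|^2}+b_\perp\Big(I-\frac{zz^T}{|z|^2}\Big)\Big).
\end{equation}
For the standard isotropic velocity fields, particles exhibit a phase transition.

\begin{theo}[K. Gaw\c edzki, M. Vergassola \cite{gv}; Y. Le Jan, O. Raimond \cite{lr}]\label{A}
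In the limit $\nu\to0$, two particles released at the same point separate if $(d-1)b_\perp>(\xi-1)b_\parallel$, and they stay together if $(d-1)b_\perp<(\xi-1)b_\parallel$.
\end{theo}

\noindent The second case requires $\xi^2>d$, so it never occurs for $d\ge4$. In the first case, the scalar is smoother than its initial value. This effect is known as anomalous regularisation.

\begin{theo}[L. Galeati, F. Grotto, M. Maurelli \cite{ggm}; T. Drivas, L. Galeati, U. Pappalettera \cite{dgp}]\label{B}
If $(d-1)b_\perp>(\xi-1)b_\parallel$, then the solution with zero diffusivity issued from any function of $L^2(\R^d)$ belongs to $L^2(\Omega\times[0,T];H^s)$ for all $s<1-\xi/2$.
\end{theo}

\noindent The incompressible case is treated in \cite{ggm}. The general one is in \cite{dgp}, together with anomalous dissipation, a sharp estimate for the two-point correlation and, for incompressible fields, a formula for the dissipation in terms of increments. Rowan \cite{ro1,ro2} obtained dissipation and regularisation for incompressible fields on the torus. The class in \cite{ro2} contains anisotropic fields, and the Obukhov--Corrsin spectrum is derived there after summation over annuli, up to logarithmic factors.

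Theorems \ref{A} and \ref{B} use rotations to reduce the problem to one variable, whereas incompressibility provides a symmetric operator. For a field with neither property, three questions have to our knowledge remained open. Where is the phase transition? Does the regularisation persist? Do the small scales forget the data, including the way in which the data depend on direction? We answer the first two for every non-degenerate $D$, and the third when $D$ is moreover smooth away from the origin.

In Section \ref{phases} we write the generator of the two-point motion in polar coordinates. This defines a real number $\lambda$, and Theorem \ref{T1} shows that its sign determines the phase. Section \ref{reg} contains the regularisation estimate, Theorem \ref{T2}. It holds at the endpoint exponent and uniformly in $\nu$. Unlike Theorem \ref{B}, it also covers the phase in which no energy is dissipated, and it identifies the loss at the transition.

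The main result is Theorem \ref{T3} in Section \ref{dual}. It gives an exact equivalent of the structure function throughout the inertial range, with no average over directions or scales. The limits after rescaling solve an elliptic equation which need not have a unique positive solution. We obtain uniqueness from a maximum principle for the dual equation satisfied by the spectrum. Three families of examples close the paper. They show that, in every dimension, particles can stay together for some field of exponent $\xi$ if and only if $\xi>1$.

\section{The two-point motion and its phases}\label{phases}

We fix $d\ge2$ and $\xi\in(0,2)$, and we set
\[\beta=2-\xi.\]
We write $\Sp$ for the unit sphere, $B_r$ for the open ball of radius $r$ centred at $0$, and $A:A'=\mathrm{tr}(AA')$ for symmetric matrices. The Fourier transform is unitary.

Let $\cN$ be the set of characteristic exponents of symmetric L\'evy processes, that is, of functions
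\begin{equation}\label{LK}
S(z)=z^TAz+\int_{\Rs}(1-\cos k\cdot z)\,M(dk),
\end{equation}
where $A$ is nonnegative definite and $M$ is a symmetric L\'evy measure. This set is closed under locally uniform limits, and the L\'evy measures then converge vaguely on $\Rs$, see Section 8 of \cite{sa}. On $\Rs$ we have $M=-(2\pi)^{-d/2}\widehat S$. If $S(z)=o(|z|^2)$ at infinity, then $A=0$.

The velocity is the time derivative of $\sum_jV_j(x)W^j_t$. Here the $W^j$ are independent Brownian motions and the $V_j$ are continuous vector fields such that $\sum_jV_j(x)V_j(y)^T=Q(x-y)$, for a continuous even function $Q$. By Bochner's theorem, $Q(z)=\int\cos(q\cdot z)\,\Pi(dq)$, where $\Pi$ is a finite even measure with values in the nonnegative definite matrices. We set $D_Q=Q(0)-Q$.

\begin{defi}\label{def}
The velocity is a Kraichnan field of exponent $\xi$ if, for some $\delta>0$,
\[D_Q(z)=D(z)+O(|z|^{\xi+\delta}),\qquad z\to0,\]
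where $D(tz)=t^\xi D(z)$ for $t>0$, and $D(z)$ is positive definite for $z\ne0$.
\end{defi}

Such a field is fixed from now on. Unless otherwise stated, the positive constants $c,C,r_0$ depend only on it, and $r_0$ may be decreased finitely many times. For $v\in\R^d$, the function $v^TDv$ is the locally uniform limit of $r^{-\xi}v^TD_Q(r\,\cdot)v\in\cN$ as $r\to0$. It is therefore a symmetric stable exponent, of the form $\int_\Sp|e\cdot z|^\xi\sigma_v(de)$. In particular, $D$ is locally H\"older continuous.

For $\nu>0$, the scalar solves the It\^o equation
\begin{equation}\label{spde}
du+\sum_jV_j\cdot\nabla u\,dW^j=\Big(\frac12Q(0):\nabla^2u+\nu\Delta u\Big)dt,
\end{equation}
which for smooth $Q$ is the Stratonovich advection-diffusion equation. The initial value $u_0\in L^2(\R^d)$ is real and deterministic, and we always normalise it by $\|u_0\|_2=1$. Since $\sum_j\|V_j\cdot\nabla u\|_2^2=\int\nabla u^TQ(0)\nabla u$, the equation is coercive. It has a unique variational solution $u^\nu$, which is continuous in $L^2$ and belongs to $L^2(\Omega\times[0,T];H^1)$, see \cite{kro}. We define the spectrum, the correlation, the structure function and the dissipated energy by
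\[a^\nu_t(k)=\e|\widehat u^\nu_t(k)|^2,\qquad R^\nu_t(z)=\int\cos(k\cdot z)\,a^\nu_t(k)\,dk,\]
\[S^\nu_T(z)=\frac12\int_0^T\e\|u^\nu_t(\cdot+z)-u^\nu_t\|_2^2\,dt=\int_0^T\big(R^\nu_t(0)-R^\nu_t(z)\big)dt,\]
\[\cE^\nu_T=2\nu\int_0^T\e\|\nabla u^\nu_t\|_2^2\,dt.\]
Finally we set
\[L_\nu=D_Q:\nabla^2+2\nu\Delta\quad(\nu\ge0),\qquad L=D:\nabla^2.\]
For $\nu>0$, the two-point motion $X^\nu$ is the diffusion with generator $L_\nu$ started at $0$. It describes the separation of two particles released at the same point and subject to independent molecular noises. Its exit time from $B_r$ is denoted by $\tau_r$.

The identities of the next lemma are known. The closed equations go back to \cite{kr} and are used in \cite{ggm,dgp}. Formula (\ref{fdr}) is the relation between dissipation and particle dispersion found in \cite{bgk}.

\begin{lemma}\label{L1}
Let $\nu>0$ and $T<\infty$.
\begin{itemize}
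\item[$1.$] The function $S^\nu_T$ belongs to $\cN\cap C^2(\R^d)$, we have $|R^\nu_T|\le1$, and
\begin{align}
L_\nu S^\nu_T&=R_0-R^\nu_T,\label{ell}\\
\cE^\nu_T&=1-R^\nu_T(0)=\e\big(1-R_0(X^\nu_T)\big).\label{fdr}
\end{align}
\item[$2.$] As $\nu$ decreases to $0$, $\cE^\nu_T$ decreases to a limit $\cE_T$ and $S^\nu_T$ increases to a continuous function $S^0_T$ which vanishes at $0$. Moreover $R^\nu_T(z)-R^\nu_T(0)\to0$ as $z\to0$, uniformly in $\nu$.
\item[$3.$] We have $\cE^\nu_\infty=1$, $S^\nu_\infty\in\cN\cap C^2(\R^d)$ and $L_\nu S^\nu_\infty=R_0$.
\end{itemize}
\end{lemma}

\begin{proof}
1. Define the positive operator
\[Ja(k)=\int a(k-q)\,(k-q)^T\Pi(dq)(k-q),\]
so that $\int Ja=\int k^TQ(0)k\,a(k)\,dk$. Expanding the squares gives $\sum_j|\widehat{V_j\cdot\nabla u}|^2=J|\widehat u|^2$ for Schwartz functions $u$, hence for $u\in H^1$. It\^o's formula for $\int_E|\widehat u^\nu_t|^2$, where $E$ is any Borel set, then yields
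\begin{equation}\label{spec}
\partial_ta^\nu=Ja^\nu-\big(k^TQ(0)k+2\nu|k|^2\big)a^\nu,
\end{equation}
each term being in $L^1([0,T]\times\R^d)$. As $|k|^2a^\nu$ is integrable, $S^\nu_T$ is in $\cN\cap C^2$. Integrating (\ref{spec}) against $\cos(k\cdot z)$ gives (\ref{ell}). At $z=0$ this is the first equality of (\ref{fdr}), which implies $|R^\nu_T|\le R_T^\nu(0)\le1$.

The average $\eps^{-1}\int_t^{t+\eps}R^\nu_s\,ds$ is a classical solution of $\partial_t=L_\nu$ with bounded derivatives. Applying It\^o's formula to it and letting $\eps\to0$, we get $R^\nu_T(0)=\e R_0(X^\nu_T)$.

2. Let $\nu>\nu'$ and $b=a^\nu-a^{\nu'}$. By (\ref{spec}),
\[\frac d{dt}\int b_+\le\int Jb_+-\int k^TQ(0)k\,b_+=0,\]
so that $a^\nu_t\le a^{\nu'}_t$. Thus $a^\nu_t$ increases to a function $a^0_t$ whose integral is at most $1$. The assertions follow by monotone and dominated convergence.

3. By (\ref{fdr}), $\int_0^\infty\!\int|k|^2a^\nu\le1/(2\nu)$. Hence $S^\nu_\infty\in\cN\cap C^2$, and for every $\eps>0$ we have $\liminf_{t\to\infty}\int_{|k|>\eps}a^\nu_t=0$. By (\ref{spec}), all the $a^\nu_t$ are bounded by the integrable function $a_0+\int_0^\infty Ja^\nu_s\,ds$. The nonincreasing function $t\mapsto\int a^\nu_t$ therefore tends to $0$, and we let $T\to\infty$ in part 1.
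\end{proof}

\noindent In accordance with part 3, we put $\cE_\infty=1$ and $R^\nu_\infty=0$.

If $f(z)=|z|^\beta\phi(z/|z|)$, then $Lf$ is homogeneous of degree $0$. The map $\phi\mapsto Lf|_\Sp$ is a uniformly elliptic operator on $\Sp$ with H\"older coefficients. By Schauder theory and the Krein--Rutman theorem, it has a real eigenvalue $\lambda$ with a positive $C^2$ eigenfunction. In other words,
\begin{equation}\label{eig}
Lh=\lambda|z|^{-\beta}h\quad\mbox{on }\Rs,
\end{equation}
for some positive $h\in C^2(\Rs)$, homogeneous of degree $\beta$. We set $h(0)=0$. The use of the Krein--Rutman theorem at the singular point of a homogeneous diffusion is classical, see for instance \cite{bp}.

\begin{rem}\label{barta}
Let $f\in C^2(\Rs)$ be positive and homogeneous of degree $\beta$. If $Lf>0$ everywhere, then $\lambda>0$. Indeed, at a point where $f/h$ attains its maximum $m$, we have $Lf\le mLh$. Considering the minimum instead shows that $\lambda<0$ if $Lf<0$ everywhere.
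\end{rem}

Since $z\cdot\nabla h=\beta h$, we have $|\nabla h|\asymp|z|^{\beta-1}$. Also $|\nabla^2h|\le C|z|^{-\xi}$. Hence, for $0<|z|\le2r_0$,
\begin{equation}\label{est1}
c|z|^\xi I\le D_Q(z)\le C|z|^\xi I,\qquad ch\le\nabla h^TD_Q\nabla h\le Ch,
\end{equation}
\begin{equation}\label{est2}
L_\nu h=\lambda|z|^{-\beta}h+O(|z|^\delta)+O(\nu|z|^{-\xi}).
\end{equation}
As $Q$ is bounded, the upper bound on $D_Q$ holds on all of $\R^d$. We shall need the following barriers.

\begin{lemma}\label{L2}
$1.$ If $\lambda>0$, then for each $\nu>0$ there is $F\in C^2(\R^d)$ such that $0\le F\le C|z|^\beta$, and $L_\nu F\ge1$ on $\overline B_{r_0}$.

$2.$ If $\lambda\le0$, there is $H\in C^2(\Rs)$ such that, for $0<|z|\le r_0$,
\[H\asymp|z|^\beta,\qquad\nabla H^TD_Q\nabla H\asymp H,\qquad L_0H\le0.\]
When $\lambda<0$, we have moreover $L_0H\le-c$ there.
\end{lemma}

\begin{proof}
1. Let $\ell=\nu^{1/\xi}$. By (\ref{est2}), there are $c_0,m>0$ such that $L_\nu h\ge c_0$ on $\overline B_{r_0}\cap\{h\ge m\ell^\beta\}$. Fix a nonnegative $\Gamma\in C_c^\infty(\R^d)$ which equals $|y|^2$ near $\{h\le2m\}$, and set $F_1(z)=\ell^\beta\Gamma(z/\ell)$. Then $\nabla^2F_1=\nu^{-1}(\nabla^2\Gamma)(z/\ell)$, and $D_Q\le C\nu I$ on the support of $F_1$. Therefore $|L_\nu F_1|\le C_1$ everywhere, and $L_\nu F_1\ge4d$ on $\{h\le2m\ell^\beta\}$.

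Fix a smooth convex function $\psi$ with $\psi=0$ on $[0,m]$ and $\psi'=1$ on $[2m,\infty)$, and set $F_2=\ell^\beta\psi(h/\ell^\beta)$. By convexity, $L_\nu F_2\ge c_0\psi'(h/\ell^\beta)$ on $\overline B_{r_0}$. So $F=F_1+c_0^{-1}(C_1+1)F_2$ satisfies $L_\nu F\ge1$ there. The bound on $F$ follows from $\Gamma(y)\le C|y|^\beta$ and $0\le\psi(t)\le t$.

2. Take $H=h-h^{1+p}$ with $0<p<\delta/\beta$. Then
\[L_0H=\big(1-(1+p)h^p\big)L_0h-p(1+p)h^{p-1}\nabla h^TD_Q\nabla h\le c\lambda+C|z|^\delta-c|z|^{p\beta}\]
near $0$, and it remains to decrease $r_0$.
\end{proof}

As in \cite{yw}, for $\eps>0$ we choose a smooth nondecreasing function $\chi_\eps$ on $[0,\infty)$ which vanishes near $0$, equals $1$ on $[\eps,\infty)$ and satisfies $t\chi_\eps'(t)\le\eps$. This is possible because $\int_0^\eps dt/t=\infty$.

\begin{theorem}\label{T1}
Let $0<T<\infty$.
\begin{itemize}
\item[$1.$] If $\lambda>0$, then $\e\tau_r\le Cr^\beta$ for all $r\le r_0$ and $\nu>0$, and $\cE_T>0$ for every $u_0$.
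\item[$2.$] If $\lambda\le0$, then $\sup_{t\le T}|X^\nu_t|\to0$ in probability as $\nu\to0$, and $\cE_T=0$ for every $u_0$.
\end{itemize}
\end{theorem}

\begin{proof}
1. The bound on $\e\tau_r$ is Dynkin's formula for $F$. Choose $r$ such that $\p(\tau_r\le T/2)\ge1/2$ for all $\nu$. For $\nu\le1$, the process $X^\nu$ is a martingale with a uniformly bounded diffusion matrix. By Doob's inequality there is $s\in(0,T/2]$, independent of $\nu$, such that $X^\nu$ moves by less than $r/2$ during $[\tau_r,\tau_r+s]$ with conditional probability at least $1/2$. Hence $\int_0^T\p(|X^\nu_t|\ge r/2)\,dt\ge s/4$.

Since $R_0$ is the characteristic function of a probability density, $\eta=\inf_{|z|\ge r/2}(1-R_0(z))$ is positive. By (\ref{fdr}), $T\cE^\nu_T\ge\int_0^T\cE^\nu_t\,dt\ge\eta s/4$.

2. The function $F_\eps=\int_0^H\chi_\eps(t)\,dt$ vanishes near $0$, is $C^2$ on $\overline B_{r_0}$, and satisfies $F_\eps\ge(H-\eps)_+$. Moreover
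\[L_0F_\eps=\chi_\eps(H)L_0H+\chi_\eps'(H)\nabla H^TD_Q\nabla H\le C\eps.\]
For fixed $\eps$, the term $2\nu\Delta F_\eps$ tends to $0$ uniformly. For $r\le r_0$ and small $\eps$, Dynkin's formula gives
\[(cr^\beta-\eps)\limsup_{\nu\to0}\p(\tau_r\le T)\le C\eps T.\]
Letting $\eps\to0$ proves the first claim. The second follows from (\ref{fdr}).
\end{proof}

\section{Anomalous regularisation in all phases}\label{reg}

Following \cite{dgp}, we read the regularity of the scalar from the equation for its correlation. What replaces the average over spheres is the positivity of $S^\nu_T$, which allows us to use the Harnack inequality of Krylov and Safonov. We need it in the following form, obtained from Theorem 4.3 of \cite{cc} and a chain of balls along $\Sp$. If $v\ge0$ is $C^2$ on $\{1/2<|y|<2\}$ and $A(y):\nabla^2v=f$, where $\Lambda^{-1}I\le A\le\Lambda I$, then
\begin{equation}\label{har}
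\max_\Sp v\le C(d,\Lambda)\big(\min_\Sp v+\sup|f|\big).
\end{equation}

\begin{theorem}\label{T2}
For all $u_0$, $\nu>0$, $T>0$ and $0<|z|\le r_0$,
\[S^\nu_T(z)\le\left\{\begin{array}{ll}
C|z|^{2-\xi},&\mbox{if }\lambda>0,\\[2pt]
C(1+T)|z|^{2-\xi}\log(1/|z|),&\mbox{if }\lambda=0,\\[2pt]
C(1+T)|z|^{2-\xi},&\mbox{if }\lambda<0.
\end{array}\right.\]
If $\lambda=0$, then $\sup_{u_0,\nu}S^\nu_1(z)\ge c|z|^{2-\xi}\log(1/|z|)$ for all small $z$.
\end{theorem}

\begin{proof}
Write $S=S^\nu_T$. By Lemma \ref{L1}, $0\le S\le2T$, $S(0)=0$ and $|L_\nu S|\le2$.

Suppose that $\lambda>0$ and let $r\le r_0$. The function $3F-S$ vanishes at $0$ and satisfies $L_\nu(3F-S)>0$ in $B_r$. Its maximum over $\overline B_r$ is thus nonnegative and is attained on the boundary, so that
\[\min_{|z|=r}S(z)\le Cr^\beta.\]
Set $v(y)=S(ry)$ and $A(y)=(D_Q(ry)+2\nu I)/(r^\xi+\nu)$. By (\ref{est1}), $A$ is elliptic on the annulus, uniformly in $r$ and $\nu$. Furthermore $|A:\nabla^2v|\le2r^2/(r^\xi+\nu)\le2r^\beta$. The first bound now follows from (\ref{har}).

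Suppose that $\lambda\le0$. Let $G=H$ if $\lambda<0$, and $G=H\log(1/H)$ if $\lambda=0$. In the latter case,
\[L_0G=\big(\log(1/H)-1\big)L_0H-H^{-1}\nabla H^TD_Q\nabla H.\]
So in both cases, for $r_0$ small, $G>0$ and $L_0G\le-c$ on $\overline B_{r_0}\setminus\{0\}$. Fix $\eps>0$. For small $\nu$ we have $L_\nu G\le-c/2$ on $\{\eps\le|z|\le r_0\}$, and the maximum principle on this annulus gives
\[S^\nu_T\le C(1+T)\,G+\max_{|y|=\eps}S^0_T(y).\]
Let $\nu\to0$ and then $\eps\to0$. By part 2 of Lemma \ref{L1}, we obtain $S^\nu_T\le S^0_T\le C(1+T)G$ for every $\nu>0$.

It remains to prove the lower bound when $\lambda=0$. By the upper bound, there is $m>0$ such that $\{h\le m\}\subset B_{r_0}$ and $S^\nu_1\le1/4$ on this set, for all $u_0$ and $\nu$. The function $\overline S=\int_0^1S^\nu_t\,dt$ satisfies $0\le\overline S\le S^\nu_1$ and
\[L_\nu\overline S=R_0-\int_0^1R^\nu_t\,dt\le R_0-1+\cE^\nu_1+S^\nu_1.\]
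Let $G_1=h\log(m/h)$. By (\ref{est1}) and (\ref{est2}), $L_0G_1\ge-C_2$ on $\{0<h\le m\}$. Fix $\eps\in(0,m)$ and let $U=\{\eps\le h\le m\}$. Choose a Gaussian $u_0$ so concentrated that $R_0\le1/8$ on $U$. Then, using Theorem \ref{T1}, choose $\nu$ so small that $\cE^\nu_1\le1/8$ and $L_\nu G_1\ge-2C_2$ on $U$. We get $L_\nu(4C_2\overline S-G_1)\le0$ on $U$, whence
\[4C_2S^\nu_1\ge G_1-\eps\log(m/\eps)\quad\mbox{on }U.\]
Taking the supremum over $u_0$ and $\nu$ and letting $\eps\to0$ completes the proof.
\end{proof}

Integrating these bounds against $|z|^{-d-2s}dz$ over $B_{r_0}$, and using $S^\nu_T\le2T$ outside this ball, we extend Theorem \ref{B} to all phases.

\begin{corollary}
For every Kraichnan field of exponent $\xi$ and every $s<1-\xi/2$, there is $C_s$ such that, for all $u_0$ and $T$,
\[\sup_{\nu>0}\int_0^T\e\|u^\nu_t\|_{H^s}^2\,dt\le C_s(1+T)\|u_0\|_2^2.\]
\end{corollary}

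\begin{rem}
When $\lambda\le0$, the scalar is regularised although its mean energy is conserved in the limit. This agrees with the picture of a coalescing flow, in which nearby points trace back to the same initial position and therefore carry the same value.
\end{rem}

\begin{rem}
Positive definiteness of $D$ is needed for $(\ref{har})$. Definition $\ref{def}$ thus leaves out degenerate fields, such as sums of shears along the coordinate axes, and our results do not contain those of \cite{ro2}.
\end{rem}

\section{Duality and Yaglom's law}\label{dual}

Until the examples at the end of this section, we assume that $D$ is $C^\infty$ on $\Rs$. We start with a standard fact on Fourier transforms.

\begin{lemma}\label{L3}
Let $b\in(0,2)$ and let constants $K_\gamma$ be given for all multi-indices $\gamma$. Suppose that $S\in\cN$ is smooth on $\Rs$, with $|\partial^\gamma S|\le K_\gamma|z|^{b-|\gamma|}$ for all $\gamma$. Then $A=0$ in $(\ref{LK})$, and $M$ has a smooth density $M_S$ such that $|\partial^\gamma M_S|\le K'_\gamma|k|^{-d-b-|\gamma|}$. On this class of functions, endowed with the topology of $C^\infty(\Rs)$, the map $(S,k)\mapsto M_S(k)$ is continuous.
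\end{lemma}

\begin{proof}
Take $\psi\in C_c^\infty(\Rs)$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}z)=1$ for $z\neq0$, and let $S_j=\psi(2^{-j}\cdot)S$. Integration by parts gives, for all $n$,
\[|\partial^\gamma\widehat S_j(k)|\le C_{\gamma,n}2^{j(d+b+|\gamma|)}(1+2^j|k|)^{-n}.\]
Summing over $j$ yields the bounds. Continuity follows by dominated convergence.
\end{proof}

Applying the lemma to the functions $v^TDv$, we find that
\begin{equation}\label{pi}
D(z)=\int(1-\cos q\cdot z)\,\pi(q)\,dq,
\end{equation}
where $\pi$ is even, smooth on $\Rs$, homogeneous of degree $-d-\xi$, and takes nonnegative definite values. Consider the operator
\[\mathcal Gf(k)=\frac12\int\big(f(k+q)+f(k-q)-2f(k)\big)\,k^T\pi(q)k\,dq.\]
It describes a self-similar jump process of wave vectors, and it is dual to $L$ in the sense that $\mathcal G_k\cos(k\cdot z)=L_z\cos(k\cdot z)$. The next proof shows that the L\'evy density of a solution of $LS=1$ is harmonic for the adjoint of $\mathcal G$. The quotient of two such densities is then harmonic for a Doob transform of this adjoint. We show that it is constant by dilation and compactness, as is done for singular solutions of elliptic equations, see for instance \cite{ass}.

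For $K>0$, let $\cS_K$ be the set of $S\in\cN\cap C^\infty(\Rs)$ such that
\[S\le K|z|^\beta\quad\mbox{and}\quad LS=1\quad\mbox{on }\Rs.\]

\begin{proposition}\label{P}
The set $\cS_K$ has at most one element. This element is homogeneous of degree $\beta$, and its L\'evy density is positive on $\Rs$.
\end{proposition}

\begin{proof}
The set $\cS_K$ is invariant under the dilations $S\mapsto t^{-\beta}S(t\,\cdot)$. Interior Schauder estimates near $\Sp$ therefore give $|\partial^\gamma S|\le K_\gamma|z|^{\beta-|\gamma|}$, uniformly over $\cS_K$. So $\cS_K$ is compact in $C^\infty(\Rs)$, and Lemma \ref{L3} applies.

\smallskip
\emph{The dual equation.} Let $S\in\cS_K$ and $N(k)=M_S(k)\,kk^T$. This even function is smooth on $\Rs$ and is $O(|k|^{\xi-d})$. It is thus locally integrable, and bounded at infinity. We claim that
\begin{equation}\label{stat}
\int\big(N(k+q)+N(k-q)-2N(k)\big):\pi(q)\,dq=0,\qquad k\ne0.
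\end{equation}
Near a given $k\neq0$, split $N$ into a function with bounded derivatives and an integrable function supported close to the origin. This shows that the integral converges absolutely, with a locally uniform bound, and that it is continuous in $k$.

The Hessian of $S$ on $\Rs$ is $O(|z|^{-\xi})$, which is locally integrable. It is also the Hessian of $S$ in the sense of distributions, because the boundary terms on $\partial B_\eps$ are $O(\eps^{d-2+\beta})$. Let $\varphi$ be a Schwartz function and $f(k)=\int e^{ik\cdot z}\varphi(z)\,dz$. From (\ref{LK}) and Fubini's theorem,
\[\int\varphi\,\nabla^2S\,dz=\int S\,\nabla^2\varphi\,dz=\int fN\,dk.\]
Replacing $\varphi$ by $(1-\cos q\cdot z)\varphi$, we obtain
\[\int(1-\cos q\cdot z)\,\varphi\,\nabla^2S\,dz=-\frac12\int f(k)\big(N(k+q)+N(k-q)-2N(k)\big)dk.\]
Now take $f\in C_c^\infty(\Rs)$, contract with $\pi(q)$ and integrate over $q$. Both sides converge absolutely. By (\ref{pi}), the left side becomes $\int\varphi\,LS=\int\varphi=f(0)=0$. This proves (\ref{stat}).

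\smallskip
\emph{A strong maximum principle.} Let $M$ be a linear combination of functions $M_S$, $S\in\cS_K$. Assume that $M\ge0$ and that $M(k_0)=0$ for some $k_0\ne0$. We show that $M\equiv0$. Equation (\ref{stat}) holds for $N=M\,kk^T$, and at a zero of $M$ its integrand is nonnegative. Hence, for distinct nonzero $k$ and $k'$,
\begin{equation}\label{prop}
M(k')=0\ \mbox{ and }\ k^T\pi(k-k')k>0\quad\Longrightarrow\quad M(k)=0.
\end{equation}
Since $D$ is positive definite, (\ref{pi}) provides $e\in\Sp$ with $k_0^T\pi(e)k_0>0$. For small $t>0$, the point $k_1=k_0+te$ satisfies $k_1^T\pi(e)k_1>0$, so $M(k_1)=0$. As $\pi$ is even and continuous, $k^T\pi(k-k_1)k>0$ for all $k$ near $k_0$. By (\ref{prop}), $M$ vanishes near $k_0$. The zero set of $M$ is thus open and closed in the connected set $\Rs$, and $M\equiv0$.

\smallskip
\emph{Conclusion.} Assume that $\cS_K$ is not empty. For $S\in\cS_K$, the equation $LS=1$ excludes $M_S\equiv0$, so $M_S>0$ everywhere. By compactness, the function
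\[(S,S',k)\mapsto M_S(k)/M_{S'}(k)\]
attains its maximum $m$ over $\cS_K\times\cS_K\times\Sp$, say at $(S_1,S_2,k_0)$. By dilation invariance, $m$ bounds this function for all $k\ne0$. So $mM_{S_2}-M_{S_1}$ is nonnegative and vanishes at $k_0$. It vanishes identically, which means that $S_1=mS_2$. Applying $L$ gives $m=1$.

We have shown that $M_S\le M_{S'}$ for all $S,S'\in\cS_K$. Hence $\cS_K$ is a single point, which is necessarily fixed by the dilations.
\end{proof}

\begin{theorem}\label{T3}
Assume that $\lambda>0$ and that $D$ is smooth on $\Rs$. There is a unique $g\in\cN\cap C^\infty(\Rs)$ which is homogeneous of degree $2-\xi$ and satisfies $D:\nabla^2g=1$ on $\Rs$. It is positive on $\Rs$. For every $u_0$ and every $T\in(0,\infty]$,
\begin{equation}\label{yag}
\frac1{2g(z)}\int_0^T\e\|u^\nu_t(\cdot+z)-u^\nu_t\|_2^2\,dt\longrightarrow\cE_T>0,
\end{equation}
as $z\to0$ and $\nu|z|^{-\xi}\to0$. Moreover, as $r\to0$ and $\nu r^{-\xi}\to0$,
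\[r^{-(d+2-\xi)}\Big(\int_0^Ta^\nu_t(k/r)\,dt\Big)dk\longrightarrow\cE_T\,M_g(k)\,dk\]
vaguely on $\Rs$, where $M_g$ is smooth, positive and homogeneous of degree $-(d+2-\xi)$.
\end{theorem}

\begin{proof}
Let $r_n\to0$ and $\nu_nr_n^{-\xi}\to0$, and set $S_n(z)=r_n^{-\beta}S^{\nu_n}_T(r_nz)$. Then $S_n\in\cN$. The first bound of Theorem \ref{T2} does not depend on $T$, so it also holds for $T=\infty$. It gives
\begin{equation}\label{bd}
0\le S_n(z)\le C|z|^\beta,\qquad|z|\le r_0/r_n.
\end{equation}
By Lemma \ref{L1},
\[\big(r_n^{-\xi}D_Q(r_nz)+2\nu_nr_n^{-\xi}I\big):\nabla^2S_n(z)=R_0(r_nz)-R^{\nu_n}_T(r_nz).\]
The coefficients converge to $D$ locally uniformly, so they are locally equicontinuous. By the same lemma, the right side converges locally uniformly to $\cE_T$, which is positive by Theorem \ref{T1}.

Fix $p>d$. The interior $W^{2,p}$ estimate (Theorem 9.11 of \cite{gt}) shows that $(S_n)$ is bounded in $W^{2,p}_{\rm loc}(\Rs)$. Together with (\ref{bd}), this implies that every subsequence has a further subsequence which converges weakly in that space and locally uniformly on $\R^d$. Its limit $S$ belongs to $\cN$ and satisfies $S\le C|z|^\beta$ and $LS=\cE_T$ almost everywhere. By Theorem 9.19 of \cite{gt}, $S$ is smooth on $\Rs$. Thus $S/\cE_T\in\cS_K$ for some $K$.

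The sets $\cS_K$ increase with $K$. By Proposition \ref{P}, their union consists of exactly one function $g$, which depends only on $D$. It is homogeneous and $M_g>0$, so $g>0$ on $\Rs$. Any function with the properties listed in the statement lies in some $\cS_K$, and hence equals $g$.

All the limits being equal, $S_n\to\cE_Tg$ locally uniformly. Uniform convergence on $\Sp$ is (\ref{yag}). The last assertion is the vague convergence of the L\'evy measures of the $S_n$.
\end{proof}

\begin{rem}
Positivity of the spectrum cannot be replaced by positivity of $S$ in Proposition $\ref{P}$. For $\xi=1$ and $v$ small, $g(z)+v\cdot z$ is another positive homogeneous solution of $LS=1$.
\end{rem}

\begin{rem}
Add to $(\ref{spde})$ a source $u_0\,dW^0_t$, where $W^0$ is a further independent Brownian motion, and start from $0$. The spectrum at time $t$ is then $\int_0^ta^\nu_s\,ds$. The case $T=\infty$ of Theorem $\ref{T3}$ is therefore the law of the forced steady state, with the injection rate in the role of $\cE_T$.
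\end{rem}

We finish by determining the sign of $\lambda$ in three situations. Smoothness of $D$ is no longer a standing assumption.

\medskip
\noindent{\bf A.~Isotropic fields and very rough fields}: For any Kraichnan field and $z\in\Sp$,
\[L|z|^\beta=\beta\big(\mathrm{tr}\,D(z)-\xi\,z^TD(z)z\big).\]
Since $d\ge2$ and $D(z)$ is positive definite, this is positive when $\xi\le1$. By Remark \ref{barta}, $\lambda>0$ for every field of exponent $\xi\le1$.

In the isotropic case (\ref{iso}), we can take $h=|z|^\beta$, and $\lambda=\beta\big((d-1)b_\perp-(\xi-1)b_\parallel\big)$. We recover the threshold of Theorem \ref{A}. When $\lambda>0$ we have $g=|z|^\beta/\lambda$, so (\ref{yag}) says that the structure function of an arbitrary initial value becomes isotropic at small scales.

\medskip
\noindent{\bf B.~Incompressible fields}: If the $V_j$ are divergence free, then so is $D$, in the sense of distributions. Hence $\int\varphi\,Lh=-\int\nabla\varphi^TD\nabla h$ for $\varphi\in C^1_c(\Rs)$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$, and take $\varphi=\chi(h)-\chi(h/\eps)$. Both $Lh$ and $h^{-1}\nabla h^TD\nabla h$ are bounded, so letting $\eps\to0$ gives
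\[\lambda\int\chi(h)\,|z|^{-\beta}h\,dz=\int|\chi'(h)|\,\nabla h^TD\nabla h\,dz>0.\]
Thus $\lambda>0$ for every $\xi\in(0,2)$, however strong the anisotropy.

\medskip
\noindent{\bf C.~Gradient fields}: Let $\xi>1$, so that $\beta<1$. Let $\sigma$ be an even measure on $\Sp$ with a smooth positive density. The covariance
\[Q(z)=\int_\Sp\int_1^\infty\cos(r\,e\cdot z)\,ee^T\,\frac{dr}{r^{1+\xi}}\,\sigma(de)\]
defines a curl free Kraichnan field. Its matrix $D$ is smooth on $\Rs$ and is a positive multiple of $D_\sigma(z)=\int|e\cdot z|^\xi\,ee^T\sigma(de)$. Let $(e_i)$ be the canonical basis. When $\sigma$ tends weakly to $\frac12\sum_i(\delta_{e_i}+\delta_{-e_i})$, the matrix $D_\sigma$ converges uniformly on $\Sp$ to $D_*=\mathrm{diag}(|z_1|^\xi,\dots,|z_d|^\xi)$.

Let $\phi$ be the even function such that $\phi(t)=t^\beta$ for $t\ge\eps$ and $\phi'(t)=\beta t^{\beta-1}\chi_\eps(t)$ for $t>0$. It is smooth and positive. Put $f_i(z)=|z|^\beta\phi(z_i/|z|)$, and let $z\in\Sp$ and $t=|z_i|$. If $t>\eps$, then $D_*:\nabla^2f_i=\beta(\beta-1)$. If $t\le\eps$, we use $\partial_j(z_i/|z|)=\delta_{ij}-z_iz_j$ and $\partial_j^2(z_i/|z|)=O(t)$ to get
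\begin{align*}
D_*:\nabla^2f_i&=t^\xi\phi''(t)+O\big(\phi(t)+t\phi'(t)+t^2|\phi''(t)|\big)\\
&=\beta(\beta-1)\chi_\eps(t)+\beta t\chi'_\eps(t)+O(\eps^\beta)\ \le\ C\eps^\beta,
\end{align*}
where $C$ depends only on $d$ and $\xi$. At least one index satisfies $|z_i|\ge d^{-1/2}$. For small $\eps$, the function $f=\sum_if_i$ therefore satisfies $D_*:\nabla^2f\le\beta(\beta-1)/2<0$ on $\Sp$. With $\eps$ now fixed, $D_\sigma:\nabla^2f<0$ on $\Sp$ as soon as $D_\sigma$ is close enough to $D_*$. By Remark \ref{barta}, $\lambda<0$ for such a field. Combining this with example A and Theorem \ref{T1}, we obtain a threshold which does not depend on the dimension.

\begin{corollary}
Let $d\ge2$. If $\xi\le1$, then every Kraichnan field of exponent $\xi$ satisfies $\cE_T>0$ for all $u_0$ and all $T>0$. If $\xi>1$, there is a gradient Kraichnan field of exponent $\xi$, with $D$ smooth on $\Rs$, for which particles stay together as $\nu\to0$ and $\cE_T=0$ for all $u_0$ and all finite $T$.
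\end{corollary}

\end{document}
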